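\documentclass[12pt,oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=1.25in]{geometry}
\usepackage[parfill]{parskip}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Null}{\mathcal{N}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\Per}{Per}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\real}{Re}

\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Conjecture}[Theorem]{Conjecture}

\begin{document}
\title[Sharp Deconfinement in High Dimensions]{A Sharp Transition from Area Law to Perimeter Law for Potts Lattice Gauge Theory in High Dimensions}
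\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $(i-1)$-dimensional $q$-state Potts lattice gauge theory on $\Z^d$ is conjectured to have a single critical inverse temperature $\beta_c$, with an area law for Wilson loops below it and a perimeter law above it. Equivalently, the probability that the boundary of a large box is null-homologous in the $i$-dimensional plaquette random-cluster model should pass from one kind of decay to the other with no intermediate phase. We prove this for all integers $i\geq2$ and $q\geq2$ once $d$ is sufficiently large. The result includes Wegner's Ising lattice gauge theory, for which sharpness was previously known only in three dimensions. We also show that the transition is of first order, that the area law holds at $\beta_c$ with free boundary conditions, and that $d\beta_c$ converges to its mean-field value.
\end{abstract}

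\section{Introduction}

The Potts model on $\Z^d$ has a sharp phase transition. Its spin correlations decay exponentially below a critical inverse temperature and stay bounded away from zero above it. This was proven for two states by Aizenman, Barsky, and Fern\'andez~\cite{ABF87}, and in general by Duminil-Copin, Raoufi, and Tassion~\cite{DCRT19}. The general proof writes a correlation as a connection probability in the random-cluster model and then explores clusters.

Potts lattice gauge theory~\cite{Weg71,KPSS80} moves the spins from the vertices to the edges, or to cells of higher dimension. Wilson loop variables take the place of spin correlations. Their expectations decay exponentially in the area of the loop at high temperature and in its perimeter at low temperature, which is Wilson's criterion for confinement and deconfinement~\cite{Wil74,OS78}. Hiraoka and Shirai~\cite{HS16} coupled this theory with a random-cluster model of plaquettes. Duncan and Schweinhart~\cite{DS22,DS23} showed that a Wilson loop expectation is the probability that the loop is null-homologous in that model. They conjectured that one critical point separates the two kinds of decay, as Aizenman, Chayes, Chayes, Fr\"ohlich, and Russo~\cite{ACCFR83} had found for independent plaquettes in $\Z^3$.

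For gauge theories, the conjecture has been approached in two situations. When the plaquettes have dimension $d-1$, their dual is a random graph. Using this, Duncan and Schweinhart~\cite{DS23} proved sharpness for $q=2$, and for $q>2$ under a conjecture of Pisztora. When $d=4$ and $q$ is very large, Laanait, Messager, and Ruiz~\cite{LMR89} proved it by a contour expansion. See~\cite{DS26} for a recent account. In the remaining cases neither the plaquettes nor their duals form a graph, and there is no cluster whose exploration decides whether a loop bounds. To our knowledge, sharpness has not been proven for Ising lattice gauge theory in any dimension $d\geq4$.

Here we prove sharpness for every $q$ and every dimension of plaquette, provided that the ambient dimension is large. The result is exact: $d$ is fixed, and no window around the critical point is left out. A first-order transition in high dimensions has long been predicted by mean-field calculations~\cite{BDI74,DPS79,Dro80}; see also the discussion in~\cite{ES05}. We confirm this prediction too, and we show that the plaquette expectation jumps at exactly the point where the area law ends.

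\subsection{Definitions, Conjectures, and Results}

Fix integers $i\geq2$ and $q\geq2$, and let $\zeta=e^{2\pi\sqrt{-1}/q}$. We call the $i$-dimensional faces of the cubical complex $\Z^d$ \emph{plaquettes} and its $(i-1)$-dimensional faces \emph{cells}. Ordinary lattice gauge theory is the case $i=2$. Chains and cochains have coefficients in $\Z_q$ unless we say otherwise.

\begin{Definition}
\emph{Potts lattice gauge theory} on a finite cubical complex $X$ is the measure on cochains $f\in C^{i-1}(X;\Z_q)$ given by
\[\nu_{X,\beta}(f)\propto\exp\Big(\beta\sum_{\sigma}\one[\delta f(\sigma)=0]\Big),\]
where the sum is over plaquettes. For an $(i-1)$-chain $\gamma$ set $W_\gamma=\zeta^{f(\gamma)}$. When $\gamma$ is a cycle this is its \emph{Wilson loop variable}.
\end{Definition}

\begin{Definition}
The \emph{plaquette random-cluster model} on $X$ is the random set of plaquettes $P$ with law
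\[\mu_{X,\beta}(P)\propto(e^\beta-1)^{|P|}\,\big|\{f:\delta f=0\text{ on }P\}\big|.\]
We write $V_\gamma$ for the event that $\gamma$ is the boundary of a finite chain supported on $P$.
\end{Definition}

For prime $q$ this is the model of~\cite{HS16,DS22} with $p=1-e^{-\beta}$. Let $\nu^{\mathbf f}_\beta$ and $\mu^{\mathbf f}_\beta$ be the infinite volume limits with free boundary conditions. For every cycle $\gamma$ we have~\cite{DS22,DS23}
\[w_\beta(\gamma)\coloneqq\E_{\nu^{\mathbf f}_\beta}(W_\gamma)=\mu^{\mathbf f}_\beta(V_\gamma).\]
A \emph{hyperrectangular boundary} is the boundary $\gamma$ of an $i$-dimensional lattice box with side lengths $n_1,\dots,n_i$. Its area is $n_1\cdots n_i$, and its perimeter is the number of its cells.

\begin{Conjecture}[Duncan and Schweinhart~\cite{DS22}]\label{conj}
For each $d>i$ there is a $\beta_c\in(0,\infty)$ such that, as the sides of a hyperrectangular boundary $\gamma$ tend to infinity, $-\log w_\beta(\gamma)/\Area(\gamma)$ has a positive finite limit if $\beta<\beta_c$, and $-\log w_\beta(\gamma)/\Per(\gamma)$ has one if $\beta>\beta_c$. If $d=2i$ then $\beta_c=\log(1+\sqrt q)$.
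\end{Conjecture}

Our main result is the following.

\begin{Theorem}\label{thm:sharp}
There is a $d_0=d_0(i,q)$ such that for every $d\geq d_0$ there is a $\beta_c\in(0,\infty)$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item If $0<\beta\leq\beta_c$, there is a $c_1(\beta)\in(0,\infty)$ such that
\[-\frac{\log w_\beta(\gamma)}{\Area(\gamma)}\to c_1(\beta)\]
as all sides of the hyperrectangular boundary $\gamma$ tend to infinity.
\item If $\beta>\beta_c$, there are $c_2(\beta),c_3(\beta)\in(0,\infty)$ such that
\[e^{-c_2\Per(\gamma)}\leq w_\beta(\gamma)\leq e^{-c_3\Per(\gamma)}\]
for every hyperrectangular boundary $\gamma$.
\end{enumerate}
\end{Theorem}

Since $w_\beta(\gamma)=\mu^{\mathbf f}_\beta(V_\gamma)$, this is also a sharpness theorem for the plaquette random-cluster model with integer $q\geq2$. By Lemma~\ref{lem:unique} and monotonicity, the same two laws hold with wired boundary conditions for all $\beta\neq\beta_c$.

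We can also locate the transition and determine its order. For a probability measure $\rho$ on $\Z_q$, let $\hat\rho(u)=\sum_a\rho(a)\zeta^{ua}$, and let $\mathcal D(\rho)$ be its relative entropy with respect to the uniform measure. Set
\[\Phi_J(\rho)=\frac Jq\sum_{u\neq0}|\hat\rho(u)|^{2i}-\mathcal D(\rho),\qquad J_c=\inf_{\rho\text{ not uniform}}\frac{q\,\mathcal D(\rho)}{\sum_{u\neq0}|\hat\rho(u)|^{2i}}.\]
Pinsker's inequality gives $J_c\geq1$, and a point mass shows that $J_c<\infty$. The uniform measure is the only maximizer of $\Phi_J$ when $J<J_c$, and it is not a maximizer when $J>J_c$. For $i=q=2$ one finds $J_c\approx1.378$.

\begin{Theorem}\label{thm:first}
Let $\sigma$ be a plaquette. As $d\to\infty$,
\[d\beta_c\to iJ_c,\qquad w_{\beta_c}(\partial\sigma)\to0,\qquad\liminf_{d\to\infty}\,\lim_{\beta\downarrow\beta_c}w_\beta(\partial\sigma)>0.\]
For large $d$ the pressure is not differentiable at $\beta_c$. Moreover, $c_1(\beta)\geq1/(20d^4)$ for all $\beta\leq\beta_c$, so the string tension jumps to zero at $\beta_c$.
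\end{Theorem}

These results fall short of Conjecture~\ref{conj} in two ways. We obtain no explicit value of $d_0$, and we say nothing about $d=4$. Also, we prove the perimeter law as a two-sided bound, without showing that its coefficient converges.

\subsection{Why does $d$ need to be large?}

The transition occurs at $\beta$ of order $1/d$, where neither the high nor the low temperature expansion is known to converge. We use the large dimension in two other ways.

First, it determines the expectations of small Wilson loops. As $d\to\infty$, either they all vanish or they behave like $m^{|\gamma|}$ for some $m>0$, where $|\gamma|$ counts cells. We prove this with the pinning method of Montanari~\cite{Mon08}, which was applied to mean-field free energies in~\cite{JKR19}.

Second, a large dimension provides many translates of a small loop within a bounded distance. We show that small Wilson loops satisfy Gaussian domination in the sense of Fr\"ohlich, Simon, and Spencer~\cite{FSS76}. The constant is a power of $d$, but averaging over translates gains a larger power. Such averages are therefore close to their means outside a very sparse set, however near $\beta$ is to $\beta_c$. This takes the place of a contour expansion. Gaussian domination was used for Polyakov loops by Borgs and Seiler~\cite{BS83}, and it was combined with mean-field theory for spin systems by Biskup and Chayes~\cite{BC03}.

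If small loops vanish, we slice the gauge theory into spin systems, following Durhuus and Fr\"ohlich~\cite{DF80}. Their couplings are too strong for Dobrushin's criterion. However, the phases of the couplings cancel, so the interaction has a small operator norm. An idea of Bauerschmidt and Bodineau~\cite{BB19} then gives decay of correlations, and with it the area law. If small loops do not vanish, we use the random-cluster model to replace each cell by a detour, so that almost every plaquette boundary becomes null-homologous. A spanning surface can then be built at a cost proportional to the perimeter.

\subsection{Outline}

Section~\ref{sec:rcm} collects facts about the plaquette random-cluster model. Section~\ref{sec:gd} proves Gaussian domination, and Section~\ref{sec:mf} finds the limits of small Wilson loops. The area law is proven in Section~\ref{sec:area} and the perimeter law in Section~\ref{sec:per}. We deduce Theorems~\ref{thm:sharp} and~\ref{thm:first} in Section~\ref{sec:proof}.

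Distances in $\Z^d$ are measured in the supremum norm, and $\tau_x$ is translation by $x$. Unnumbered constants $C$ and $c$ may depend on $i$, on $q$, and on parameters that have been fixed. They never depend on $d$ or on the size of a hyperrectangle.

\section{The Plaquette Random-Cluster Model}\label{sec:rcm}

Most of this section is standard; compare~\cite{Gri06,DS22,DS24}. We include proofs of the versions that we need.

\subsection{Monotonicity}

On a finite complex, allow a separate coupling $\beta_\sigma\geq0$ for each plaquette, and restrict $f$ to a subgroup $\Gamma$ of the cochains. Set
\[Z(P)=\{f\in\Gamma:\delta f=0\text{ on }P\},\qquad\Null(P)=\{\gamma:f(\gamma)=0\text{ for all }f\in Z(P)\}.\]
Expanding the Boltzmann weight couples $f$ with a set $P$ of weight $|Z(P)|\prod_{\sigma\in P}(e^{\beta_\sigma}-1)$. Given $P$, the cochain $f$ is uniform on $Z(P)$, so $\E[W_\gamma\mid P]=\one[\gamma\in\Null(P)]$. By duality for finite abelian groups, $\Null(P)$ is generated by the annihilator of $\Gamma$ and the boundaries of the plaquettes in $P$. When $\Gamma$ contains all cochains, $\{\gamma\in\Null(P)\}$ is the event $V_\gamma$.

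Given the other plaquettes, the odds that $\sigma\in P$ are
\begin{equation}\label{eq:odds}
(e^{\beta_\sigma}-1)/\mathrm{ord}(\sigma),
\end{equation}
where $\mathrm{ord}(\sigma)\in[1,q]$ is the order of $\partial\sigma$ modulo $\Null(P\setminus\sigma)$. These odds increase with $P$ and $\beta_\sigma$, and they increase when $\Gamma$ shrinks. By Holley's theorem~\cite[Chapter 2]{Gri06}, $P$ is positively associated, and both $P$ and $\Null(P)$ increase stochastically when the couplings grow or $\Gamma$ shrinks. In particular,
\begin{equation}\label{eq:fkg}
\E(W_{\gamma+\gamma'})\geq\E(W_\gamma)\,\E(W_{\gamma'}).
\end{equation}

\begin{Lemma}\label{lem:sprinkle}
If $0<\beta<\beta'$, there is an $\varepsilon>0$ such that $\mu^{\mathbf f}_{\beta'}$ stochastically dominates the union of $\mu^{\mathbf f}_\beta$ with an independent Bernoulli plaquette percolation of parameter $\varepsilon$.
\end{Lemma}

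\begin{proof}
It suffices to treat a finite complex with $\varepsilon=\varepsilon(\beta,\beta',q)$. Sample $P$ and $P'$ one plaquette at a time, using the same uniform variables $U_\sigma$. Given the plaquettes revealed so far, the odds that $\sigma\in P$ are $e^\beta-1$ times the conditional expectation of $1/\mathrm{ord}(\sigma)$ given also $\sigma\notin P$. If $P\subset P'$ so far, this expectation is at least as large for $P'$, and it lies in $[1/q,1]$. The conditional probabilities of $\sigma\in P$ and $\sigma\in P'$ therefore satisfy $a_\sigma'\geq a_\sigma+\varepsilon$. Given $P$, the variables $U_\sigma$ with $\sigma\notin P$ are independent and uniform on $(a_\sigma,1]$, and $\sigma\in P'$ whenever $U_\sigma\leq a_\sigma+\varepsilon$.
\end{proof}

\subsection{The Model in Infinite Volume}

Let $\Lambda_n=[-n,n]^d$. The wired measure on $\Lambda_n$ takes $\Gamma$ to be the cochains that vanish on $\partial\Lambda_n$. Wilson loop expectations increase with $n$ for free boundary conditions and decrease for wired ones. On a large torus $\T^d_N$ they lie between the two. We regard an infinite volume gauge measure as the law of $\delta f$, which is determined by its Wilson loop expectations.

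The free random-cluster measures can be coupled so that $P$ increases with $n$, and then $\Null(P)$ increases to the group $\Null$ of finite boundaries in the limit. Passing to a joint weak limit, we obtain a coupling of $\nu^{\mathbf f}_\beta$ with $\Null$ in which
\begin{equation}\label{eq:cond}
\E[W_\gamma\mid\Null]=\one[\gamma\in\Null]\quad\text{for every cycle }\gamma.
\end{equation}

\begin{Lemma}\label{lem:basic}
For each cycle $\gamma$, the function $\beta\mapsto w_\beta(\gamma)$ is nondecreasing and left-continuous. For $\beta>0$ and hyperrectangular boundaries, $-\log w_\beta(\gamma)/\Area(\gamma)$ has a finite limit as all sides tend to infinity, and $w_\beta(\gamma)\leq e^{-c_3\Per(\gamma)}$ for some $c_3(\beta,d)>0$.
\end{Lemma}

\begin{proof}
The function $w_\beta(\gamma)$ is an increasing limit of continuous nondecreasing functions. By~\eqref{eq:fkg}, $-\log w_\beta(\gamma)$ is subadditive in each side length, and it is finite by~\eqref{eq:odds}. This gives the limit. For the last claim, choose a positive fraction of the cells of $\gamma$ so that no two lie in a common plaquette. On $V_\gamma$ each of them lies in a plaquette of $P$. By~\eqref{eq:odds}, each fails to do so with conditional probability at least $e^{-2d\beta}$.
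\end{proof}

The \emph{pressure} is the limit of the logarithm of the partition function divided by the volume. It is convex in $\beta$ and does not depend on the boundary conditions. Call $\beta$ \emph{regular} if the pressure is differentiable there. All but countably many $\beta$ are regular.

\begin{Lemma}\label{lem:unique}
If $\beta>0$ is regular, the free, wired, and periodic laws of $\delta f$ have the same limit. Moreover, $w_\beta(\gamma+\tau_x\gamma')\to w_\beta(\gamma)w_\beta(\gamma')$ as $|x|\to\infty$.
\end{Lemma}

\begin{proof}
The derivative of the pressure determines the limiting probability that $\delta f(\sigma)=0$, and hence the probability that $\sigma\in P$, for both free and wired boundary conditions. The two limiting laws of $P$ are stochastically ordered, so they are equal.

Fix a finite set $A$ of plaquettes. In finite volume, let $\E'$ denote expectation given $P\cap A=\emptyset$, and let $K\subset\Z_q^A$ be the image of $Z(P)$ under $f\mapsto\delta f|_A$. Then
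\[\frac{\mu(A\subset P)}{\mu(P\cap A=\emptyset)}=(e^\beta-1)^{|A|}\,\E'\frac1{|K|},\qquad\nu(\delta f|_A=a)\propto e^{\beta\,\#\{\sigma:a_\sigma=0\}}\,\E'\frac{\one[a\in K]}{|K|}.\]
The conditioning sets the couplings on $A$ to zero, so we can couple the two boundary conditions with $K^{\mathbf w}\subset K^{\mathbf f}$. By the first identity these groups are equal with probability tending to one. By the second, the laws of $\delta f|_A$ have the same limit. The periodic measures lie in between.

Finally, the lower bound on $w_\beta(\gamma+\tau_x\gamma')$ is~\eqref{eq:fkg}. For the upper bound, shrink $\Gamma$ to the cochains supported inside $\Lambda_n$ and $\tau_x\Lambda_n$. This gives a product of two wired expectations, and we let $n\to\infty$.
\end{proof}

\section{Gaussian Domination}\label{sec:gd}

There are $(d-i+1)/i$ plaquettes per cell, so we set
\[J=\beta(d-i+1)/i.\]
Call $\beta$ \emph{admissible} if it is regular and $J_c/2\leq J\leq2J_c$. Then $\beta$ is of order $1/d$. In Sections~\ref{sec:gd}--\ref{sec:per}, $\beta$ is admissible, $d$ is large, and we write $w=w_\beta$.

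A \emph{pattern} is an integral $(i-1)$-cycle with coefficients in $\{0,\pm1\}$ that is supported in a unit cube of $\Z^d$. Its \emph{dimension} is the least dimension of such a cube, and $|\gamma|$ is the number of its cells.

\subsection{The Basic Inequality}

Let $\gamma$ be a nonzero pattern of dimension at most $K$. Choose $n=i+4$ coordinate directions orthogonal to its cube. Let $\nabla$ be the discrete gradient in these directions, and let $G$ be the Green's function of $\nabla^*\nabla$ on $\Z^d$. Then $G(x,y)=0$ unless $x-y$ lies in the span of these directions, and
\begin{equation}\label{eq:green}
0\leq G(x,y)\leq C(1+|x-y|)^{-(i+2)}.
\end{equation}

\begin{Proposition}\label{prop:gd}
For $u\in\Z_q$, set $\xi_x=W_{u\tau_x\gamma}$. There is a $C=C(K)$ such that for every finitely supported $h:\Z^d\to\R$,
\[\log\E\exp\Big(\sum_xh_x\big(\real\xi_x-w(u\gamma)\big)\Big)\leq Cd^{|\gamma|}\langle h,Gh\rangle.\]
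\end{Proposition}

\begin{proof}
We first work on $\T^d_N$ with $N$ large and even. Let $\kappa=cd^{-|\gamma|}$, with $c$ small. For a real function $h$ on the vertices, define
\[\Xi(h)=\E\exp\Big(\frac\kappa2\sum_{xy}\big(|\xi_x-\xi_y|^2-|\xi_x+h_x-\xi_y-h_y|^2\big)\Big),\]
where the sum is over edges in the chosen directions. We claim that $\Xi(h)\leq1$.

Cut the torus in half along two hyperplanes that bisect edges in one of the chosen directions. Each translate of $\gamma$ lies in one half. The integrand is unchanged if we add a coboundary to $f$. By adding coboundaries of $(i-2)$-cochains supported next to the cuts, we may therefore assume that $f$ vanishes on all cells that cross a cut. Reflect one half onto the other, so that a configuration becomes a pair $(f,f')$ on a single half. A plaquette that crosses a cut now has weight $e^{\beta\one[f(e)=f'(e)]}$, where $e$ is its face in that half. The factors that involve both halves are
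\begin{equation}\label{eq:kernel}
\prod_ee^{\beta\one[f(e)=f'(e)]}\prod_xe^{\frac\kappa2|\xi_x-\xi'_x|^2}\qquad\text{and}\qquad\prod_xe^{-\frac\kappa2|\xi_x+h_x-\xi'_x-h'_x|^2},
\end{equation}
with $e$ and $x$ ranging over the two slices next to the cuts.

The second expression is a positive semidefinite kernel in $(f,h)$ and $(f',h')$. We check that the first is too. Each cell lies in at most $|\gamma|$ translates of $\gamma$. So the first expression is a product of kernels $e^{b\one[f(e)=f'(e)]}$ with $b\geq0$, which are positive semidefinite, and of the kernels
\[\exp\Big(\frac\beta{|\gamma|}\sum_{e\in\tau_x\gamma}\one[f(e)=f'(e)]\Big)\cdot e^{\frac\kappa2|\xi_x-\xi_x'|^2}.\]
View the latter as a matrix indexed by $\Z_q^{|\gamma|}$. Its first factor is a tensor power whose least eigenvalue is at least $(\beta/|\gamma|)^{|\gamma|}$. Multiplying by the second factor changes each entry by at most $C\kappa$. The matrix thus remains positive definite if $c$ is small enough. By the Schur product theorem, the product of all the factors in~\eqref{eq:kernel} is positive semidefinite.

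The Cauchy--Schwarz inequality now gives $\Xi(h)^2\leq\Xi(h_+)\Xi(h_-)$, where $h_\pm$ are the symmetric extensions of $h$ from the two halves. We finish as in~\cite{FSS76}. The function $\Xi$ depends only on $\nabla h$ and tends to zero as $\nabla h\to\infty$, so it has a maximizer. Choose one with the fewest edges on which $\nabla h\neq0$. If there is such an edge, cut through it. Then $h_+$ and $h_-$ are both maximizers, and one of them has fewer such edges. So $\nabla h=0$ at the maximum, which proves the claim.

Expand the squares, set $h=-v/\kappa$, and let $N\to\infty$ using Lemma~\ref{lem:unique}. For finitely supported $v$ we obtain
\[\E\exp\langle\nabla^*\nabla v,\real\xi\rangle\leq\exp\big(\|\nabla v\|^2/2\kappa\big).\]
Write $\nabla^*\nabla=2n(1-Q)$, where $Q$ is the simple random walk kernel in the chosen directions. Given $h$, take $v=(2n)^{-1}\sum_{s<t}Q^sh$, so that $\nabla^*\nabla v=h-Q^th$. As $t\to\infty$, we have $\|\nabla v\|^2\to\langle h,Gh\rangle$. By the second part of Lemma~\ref{lem:unique}, the bounded variable $\langle Q^th,\real\xi\rangle$ tends to $w(u\gamma)\sum_xh_x$ in probability. The proposition follows.
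\end{proof}

\subsection{Concentration of Smoothed Observables}

\begin{Definition}
A \emph{smoothed observable of complexity $K$} is a finite sum
\[F=a_0+\sum_{j\geq1}a_j\sum_z\pi_j(z)\real W_{u_j\tau_z\gamma_j},\qquad\sum_{j\geq1}|a_j|\leq K.\]
Here each $\gamma_j$ is a nonzero pattern of dimension at most $K$, and each $\pi_j$ is a probability measure with atoms at most $Kd^{-|\gamma_j|-5}$. Both are supported within distance $K$ of the origin. We write $F(y)$ for the translate of $F$ by $y$.

A finite set $Y\subset\Z^d$ is \emph{$K$-thin} if every ball of radius $r\geq1$ contains at most $Kr^{i+1}$ of its points.
\end{Definition}

\begin{Proposition}\label{prop:conc}
Let $F$ have complexity $K$ and let $Y$ be $K$-thin. Then $\mathrm{Var}(F)\leq Cd^{-5}$, and for every $\eta>0$,
\[\Prob\big(F(y)>\E F+\eta\text{ for all }y\in Y\big)\leq\exp(-c\eta^2d^5|Y|).\]
The same bound holds with $\E[F(y)\mid\Null]$ in place of $F(y)$. The constants depend on $K$.
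\end{Proposition}

\begin{proof}
It suffices to prove that for all real $\lambda$,
\begin{equation}\label{eq:mgf}
\log\E\exp\Big(\lambda\sum_{y\in Y}(F(y)-\E F)\Big)\leq C\lambda^2d^{-5}|Y|,
\end{equation}
since by Jensen's inequality this passes to conditional expectations. By H\"older's inequality we may assume that $F$ has one term $(u,\gamma,\pi)$. Let $h=\sum_{y\in Y}\pi(\cdot-y)$. For given $x$ and $y$, at most $(2K+1)^{i+4}$ points $z$ have $G(x,z)\pi(z-y)\neq0$. By~\eqref{eq:green} and thinness,
\[Gh(x)\leq Cd^{-|\gamma|-5}\sum_{y\in Y}(1+|x-y|)^{-(i+2)}\leq Cd^{-|\gamma|-5}.\]
So $\langle h,Gh\rangle\leq Cd^{-|\gamma|-5}|Y|$, and Proposition~\ref{prop:gd} applied to $\lambda h$ gives~\eqref{eq:mgf}.
\end{proof}

\section{The Mean-Field Limit}\label{sec:mf}

Up to lattice symmetries, there are finitely many patterns of each dimension. So the convergence in the next proposition is uniform over patterns of bounded dimension.

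\begin{Proposition}\label{prop:mf}
Let $d\to\infty$ along a sequence, with admissible $\beta=\beta(d)$. Along a subsequence, $J$ converges to some $J_*$, and there is a maximizer $\rho$ of $\Phi_{J_*}$ such that
\[w(u\gamma)\to|\hat\rho(u)|^{|\gamma|}\]
for every nonzero pattern $\gamma$ and every $u\in\Z_q$. Moreover, either $\rho$ is uniform or $\hat\rho(1)\neq0$.
\end{Proposition}

\begin{proof}
Assume that $J\to J_*$. By Lemma~\ref{lem:unique} we may compute on a torus $\T^d_N$, with $N=N(d)$ growing fast enough. We write $H$ for entropy and $I$ for mutual information.

\emph{Step 1: pinning.} Let $R_t$ contain each cell independently with probability $t$, independently of $f$. For a cell $e$, let $h(t)$ be the average over $R_t$ of $H(f(e)\mid f|_{R_t\setminus e})$. By symmetry $h$ does not depend on $e$, and
\[-h'(t)=\sum_{e'\neq e}\E\,I\big(f(e);f(e')\,\big|\,f|_{R_t\setminus\{e,e'\}}\big).\]
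Let $\epsilon=1/\log d$. Since $0\leq h\leq\log q$, we can fix $t\in[\epsilon,2\epsilon]$ at which this sum is at most $\epsilon^{-1}\log q$.

Fix $r$, and let $E$ be the set of cells in $[0,1]^r$. If $e,e'\in E$ are distinct, then $e'$ extends, or is displaced from $e$, in some direction orthogonal to $e$. Exchanging that direction with any of the last $d-r$ directions fixes $e$ and gives $d-r$ distinct images of $e'$. The term of $e'$ in the sum is therefore at most $\log q/(\epsilon(d-r))$. For each $A\subset E\setminus\{e,e'\}$, the set $R_t$ meets $E\setminus\{e,e'\}$ exactly in $A$ with probability at least $\epsilon^{|E|}$. Hence
\[\E\,I\big(f(e);f(e')\,\big|\,f|_{A\cup(R_t\setminus E)}\big)\leq\frac{\log q}{\epsilon^{|E|+1}(d-r)}\to0.\]

Let $\mathcal F$ be generated by $R_t$ and $f|_{R_t}$, and let $\rho_e$ be the conditional law of $f(e)$ given $\mathcal F$. With probability tending to one, $R_t\cap E=\emptyset$. By the chain rule and Pinsker's inequality, the expected total variation distance between the conditional law of $f|_E$ and $\bigotimes_{e\in E}\rho_e$ tends to zero.

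\emph{Step 2: the free energy.} Let $M$ be the number of cells and $\mathcal Z$ the partition function. Give every cell the same law $\rho$, independently. A plaquette has $i$ faces of each sign, so $\delta f(\sigma)=0$ with probability $q^{-1}\sum_u|\hat\rho(u)|^{2i}$. The Gibbs variational principle gives
\[M^{-1}\log\mathcal Z\geq\log q+J/q+\max\Phi_J.\]
In the other direction, $M^{-1}\log\mathcal Z=M^{-1}H(f)+J\,\Prob(\delta f(\sigma)=0)$ and $H(f)\leq tM\log q+\sum_e\E H(\rho_e)$. By Step 1,
\[M^{-1}\log\mathcal Z\leq\log q+\frac Jq-\E\mathcal D(\rho_e)+\frac Jq\sum_{u\neq0}\E\real\prod_{e\in\partial\sigma}\hat\rho_e(\pm u)+o(1),\]
where the signs are those of the faces. Comparing the two bounds,
\[\E\big[\max\Phi_J-\Phi_J(\rho_e)\big]+\frac Jq\sum_{u\neq0}\E\Big[\frac1{2i}\sum_{e\in\partial\sigma}|\hat\rho_e(u)|^{2i}-\real\prod_{e\in\partial\sigma}\hat\rho_e(\pm u)\Big]\leq o(1).\]
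Every bracket is nonnegative, by the inequality of arithmetic and geometric means.

Pass to a subsequence along which the measures $\rho_e$, for $e$ in the cubes $[0,1]^r$, converge jointly in law. In the limit every bracket vanishes almost surely. Thus each $\rho_e$ maximizes $\Phi_{J_*}$, and $|\hat\rho_e(u)|=m_u$ does not depend on $e$. If $m_u>0$, the arguments of the numbers $\hat\rho_e(u)$ form a cocycle with values in $\R/2\pi\Z$. Every integral cycle in a cube is a boundary, so this cocycle vanishes on patterns. By Step 1,
\begin{equation}\label{eq:mixture}
w(u\gamma)\to\E\,m_u^{|\gamma|}.
\end{equation}

\emph{Step 3: $m_u$ is not random.} Let $F$ be the average of $\real W_{u\tau_z\partial\sigma}$ over the $0/1$ vectors $z$ that are orthogonal to $\sigma$ and have $2i+5$ ones. This is a smoothed observable of bounded complexity. For $z\neq z'$, the cycles $\tau_z\partial\sigma\pm\tau_{z'}\partial\sigma$ are patterns with $4i$ cells. So~\eqref{eq:mixture} gives $\E F\to\E m_u^{2i}$ and $\E F^2\to\E m_u^{4i}$. Since $\mathrm{Var}(F)\to0$ by Proposition~\ref{prop:conc}, $m_u$ is almost surely constant. We take $\rho$ to be a realization of $\rho_e$.

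\emph{Step 4: there is no partial order.} By~\eqref{eq:fkg}, the set $\{u:m_u>0\}$ is a subgroup of $\Z_q$. Let $s$ be its order. We must show that $s=1$ or $s=q$, which is immediate if $q$ is prime. Suppose that $2\leq s\leq q/2$. Then $\rho$ is the uniform lift of a nonuniform measure $\bar\rho$ on $\Z_s$, and $0<\mathcal D(\rho)=\mathcal D(\bar\rho)<\log q$.

For the Curie--Weiss--Potts model, the uniform measure maximizes $\frac b2\sum_a\bar\rho(a)^2-\mathcal D(\bar\rho)$ whenever $b\leq b_s$, where $b_2=2$ and $b_s=2(s-1)\log(s-1)/(s-2)$ for $s\geq3$~\cite{EW90}. Therefore
\[\sum_{u\neq0}|\hat\rho(u)|^{2i}\leq s\sum_a\big(\bar\rho(a)-1/s\big)^2\leq\frac{2s}{b_s}\mathcal D(\rho).\]
Also $2s/b_s<(2s-1)/\log(2s)\leq(q-1)/\log q$. The first inequality is checked directly for $s=2,3$, and it follows from $(s-1)^2\geq2s$ for $s\geq4$. Since $\rho$ is a maximizer,
\[0\leq\Phi_{J_*}(\rho)\leq\mathcal D(\rho)\Big(\frac{J_*}q\cdot\frac{2s}{b_s}-1\Big)<\log q\Big(\frac{J_*}q\cdot\frac{q-1}{\log q}-1\Big).\]
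The right side is the value of $\Phi_{J_*}$ at a point mass, which is a contradiction.
\end{proof}

\section{The Area Law}\label{sec:area}

\begin{Proposition}\label{prop:area}
Let $d\to\infty$ along a sequence, with admissible $\beta$. Suppose that $w(u\gamma)\to0$ for every $u\neq0$ and every nonzero pattern $\gamma$. Then for all large $d$ in the sequence,
\begin{equation}\tag{A}
w_\beta(\gamma)\leq\exp\Big(-\frac{\Area(\gamma)}{20d^4}\Big)
\end{equation}
for every hyperrectangular boundary whose sides are at least $100d^4$.
\end{Proposition}

\subsection{Slicing into Spin Systems}

Let $D=d-i+1$ and write $\Z^d=\Z^{i-1}\times\Z^D$. For $t\in\Z^{i-1}$, let $Q_t=t+[0,1]^{i-1}$. For neighboring sites $x,y\in\Z^D$, set
\[g_t(x)=f(Q_t\times\{x\}),\qquad\alpha_t(x,y)=(-1)^{i-1}f(\partial Q_t\times[x,y]).\]
We work in a large box with free boundary conditions. Let $\mathcal G$ be generated by the values of $f$ on the cells that are not of the form $Q_t\times\{x\}$. Given $\mathcal G$, the \emph{layers} $g_t$ are independent, and $g_t$ has weight
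\[\exp\Big(\beta\sum_{xy}\one[g_t(y)-g_t(x)+\alpha_t(x,y)=0]\Big).\]
Let $\gamma$ bound the box $\prod_{j<i}[0,n_j]\times[x_0,x_1]$, where $[x_0,x_1]$ is a segment of length $n_i$ along a coordinate axis. Then
\begin{equation}\label{eq:slice}
|\E[W_\gamma\mid\mathcal G]|=\prod_t\big|\E[\zeta^{g_t(x_1)-g_t(x_0)}\mid\mathcal G]\big|,
\end{equation}
where the product is over the $n_1\cdots n_{i-1}$ layers that meet the box in a plaquette.

Fix a layer and drop the index $t$. For $u\neq0$, define a Hermitian matrix by $A_u(x,y)=\zeta^{u\alpha(x,y)}$ for neighbors and $A_u(x,y)=0$ otherwise. Let $A=\bigoplus_{u\neq0}A_u$ and $s_x=q^{-1/2}(\zeta^{ug(x)})_{u\neq0}$. We regard $\C^{q-1}$ as a real Euclidean space. Then $|s_x|$ is a constant less than one, and the weight of the layer is proportional to $\exp(\frac\beta2\langle s,As\rangle)$. The row sums of $\beta|A_u|$ are at most $2D\beta=2iJ\leq4iJ_c$. They need not be small, but the operator norm will be.

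Fix an even integer $k$, and let $\ell=(8i+1)k$. We take $k$ so large that
\begin{equation}\label{eq:k}
4iJ_c\big(2\sqrt{q/k!}\,\big)^{1/(k+\ell)}\leq1/10.
\end{equation}
Let $v$ be uniform among the vectors in $\Z^D$ with $k$ entries $\pm1$ and all others zero. Let $z$ be the endpoint of an independent $\ell$-step simple random walk from $x$. Define
\[F(t,x)=\sum_{u\neq0}\E_{z,v}\Big|\frac{A_u^k(z,z+v)}{k!}\Big|^2.\]
Call $x$ \emph{good} in layer $t$ if $F(t,x)\leq q/k!$, and \emph{bad} otherwise.

The entry $A_u^k(z,z+v)$ is a sum over the $k!$ monotone paths from $z$ to $z+v$. Equal pairs of paths contribute $(q-1)/k!$ to $F$. A pair of distinct paths $\omega,\omega'$ contributes a Wilson loop variable of $\pm u\,\partial Q_t\times(\omega-\omega')$. The cycle $\partial Q_t\times(\omega-\omega')$ is a nonzero pattern with at most $4(i-1)k$ cells. The law of $z$ has atoms at most $Cd^{-\ell/2}$, and $\ell/2\geq4(i-1)k+5$. So $F$ is a smoothed observable of bounded complexity, and $\E F\to(q-1)/k!$. By Proposition~\ref{prop:conc}, for each fixed $K$ and every $K$-thin set $Y$,
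\begin{equation}\label{eq:badsites}
\Prob\big(x\text{ is bad in layer }t\text{ for all }(t,x)\in Y\big)\leq e^{-cd^5|Y|}.
\end{equation}

\begin{Lemma}\label{lem:norm}
If $U$ is a set of good sites and $A_U$ is the restriction of $A$ to $U$, then $\|\beta A_U\|\leq1/10$.
\end{Lemma}

\begin{proof}
At most a fraction $k^2/D$ of the $k$-step walks use a direction twice. Bound the first $\ell$ steps trivially and apply the Cauchy--Schwarz inequality to the last $k$. For a good site $x$ this gives
\[\sum_y|A_u^{k+\ell}(x,y)|\leq(2D)^{k+\ell}\big(k^2/D+\sqrt{F(t,x)}\big)\leq(2D)^{k+\ell}\cdot2\sqrt{q/k!}.\]
Let $\phi$ be a unit vector supported in $U$. Since $k+\ell$ is even, $|\langle\phi,A_u\phi\rangle|^{k+\ell}\leq\langle\phi,A_u^{k+\ell}\phi\rangle$. The right side is at most the largest of these row sums over $x\in U$. Now use~\eqref{eq:k}.
\end{proof}

\subsection{Decay of Correlations on Good Sites}

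The next proof uses the Gaussian decomposition of~\cite{BB19}.

\begin{Lemma}\label{lem:decay}
Let $S\subset U$ be finite sets of good sites. Fix the spins outside $U$ in two ways that agree within distance $R\geq2$ of $S$. Then the two conditional laws of $g|_S$ are within total variation distance $C|U|e^{-R/d}$.
\end{Lemma}

\begin{proof}
Let $M=\beta A_U+1/5$, so that $1/10\leq M\leq3/10$. The two laws on $U$ have weights $\exp(\frac12\langle s,Ms\rangle+\langle b,s\rangle)$, with fields $b$ and $b'$. The fields are bounded by $C$ at each site, and they agree at distance less than $R$ from $S$.

Given $s$, let $\phi$ be Gaussian with mean $Ms$ and covariance $M$. Given $\phi$, the spins are independent with weights $e^{\langle\phi_x+b_x,s_x\rangle}$. The density of $\phi$ is proportional to
\[\exp\Big(-\frac12\langle\phi,M^{-1}\phi\rangle+\sum_xV(\phi_x+b_x)\Big),\]
where $V$ is the logarithmic moment generating function of a uniform spin. Since $|s_x|\leq1$, the map $\nabla V$ is $1$-Lipschitz. The density is stationary for
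\[d\phi=\big(-\phi+M\nabla V(\phi+b)\big)\,dt+\sqrt{2M}\,dB.\]
Run the stationary processes for $b$ and $b'$ with the same Brownian motion, and use the norm $\|\phi\|_*^2=\sum_xe^{-2\dist(x,S)/d}|\phi_x|^2$. The weights in this norm change by a factor of at most $e^{1/d}$ between neighbors, so
\[\|M\|_*\leq3/10+2D\beta(e^{1/d}-1)\leq1/2.\]
Therefore
\[\frac d{dt}\|\phi-\phi'\|_*\leq-\frac12\|\phi-\phi'\|_*+\frac12\|b-b'\|_*.\]
Letting $t\to\infty$, we obtain a coupling in which $\|\phi-\phi'\|_*\leq\|b-b'\|_*\leq C|U|^{1/2}e^{-R/d}$. Given $\phi$ and $\phi'$, the spins on $S$ can be coupled to differ with probability at most $\sum_{x\in S}|\phi_x-\phi_x'|\leq|S|^{1/2}\|\phi-\phi'\|_*$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:area}}

Estimate~\eqref{eq:badsites} applies only to thin sets, so we need to extract thin sets from paths. We use dyadic trees, as in~\cite{Rat15,GRS22}. Let $r_m=(3/2)^m$, $R_0=0$, and $R_{m+1}=2R_m+6+r_m$. Then $R_m\leq8\cdot2^m$.

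\begin{Lemma}\label{lem:tree}
For each $m$ and $x\in\Z^D$ there is a family $\mathcal Y_m(x)$ of at most $e^{Cd2^m}$ sets, each with $2^m$ points, such that the following hold.
\begin{enumerate}[label=(\alph*)]
\item Every path from $x$ with steps of length at most $3$ that reaches distance $R_m$ from $x$ contains a member of $\mathcal Y_m(x)$.
\item A member has at most $Cr^2$ points in any set of diameter $r\geq1$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\mathcal Y_0(x)=\{\{x\}\}$. Let $\mathcal Y_{m+1}(x)$ consist of the unions $Y\cup Y'$ with $Y\in\mathcal Y_m(x)$, $Y'\in\mathcal Y_m(x')$, $|x'-x|\leq R_{m+1}+3$, and $\dist(Y,Y')\geq r_m$. Then $|\mathcal Y_{m+1}|\leq|\mathcal Y_m|^2(2R_{m+1}+7)^D$, which gives the count.

For (a), stop the path at the first point $x'$ at distance at least $R_{m+1}$ from $x$. Follow it forward from $x$ and backward from $x'$, each time until it has moved distance $R_m$. The two pieces are at distance at least $R_{m+1}-2R_m-6=r_m$, and we apply induction to each. For (b), a set of diameter less than $r_j$ meets at most one subtree of height $j$, and $2^j\leq r_j^2$.
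\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:area}]
Divide $\Z^D$ into blocks of side $d^4$, and measure distances between blocks in the block lattice. A block is bad in a layer if it contains a bad site. Let $o$ be the block of $x_0$, and let $m$ be the largest integer with $8\cdot2^m+7\leq n_i/d^4$. Then $m\geq1$ and $2^m\geq n_i/(20d^4)$. The block of $x_1$ is at distance at least $R_m+6$ from $o$. Set $\epsilon=e^{-d^3/2}$.

Fix $\mathcal G$ and a layer. We couple the layer conditioned on $g(x_0)=0$ with the layer conditioned on $g(x_0)=1$, by a block version of disagreement percolation~\cite{BM94}. Start with $\mathcal C=\{o\}$ and repeat the following.
\begin{itemize}
\item If a bad block outside $\mathcal C$ lies within distance $3$ of $\mathcal C$, add it to $\mathcal C$.
\item Otherwise, choose an unsampled block at distance exactly $2$ from $\mathcal C$. Sample its spins in both copies, using an optimal coupling of their laws given the spins already sampled. If the results differ, say that the block \emph{fails} and add it to $\mathcal C$.
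\end{itemize}
Stop when neither step is possible or when $\mathcal C$ reaches distance $R_m$ from $o$. In the latter case, say that the exploration \emph{escapes}.

When a block is sampled, all sites in it and in the adjacent blocks are good, and the spins already fixed there agree. Condition also on all spins outside these $3^D$ blocks. By Lemma~\ref{lem:decay}, the block fails with probability at most $C(3d^4)^De^{-d^3}\leq\epsilon$. Hence any given $j$ blocks all fail with probability at most $\epsilon^j$.

If there is no escape, all blocks at distance $2$ from $\mathcal C$ have been sampled and agree, and every disagreement lies in $\mathcal C$. By the Markov property we can then make the two copies agree at $x_1$. The layer is invariant under adding a constant to $g$, so the two conditional means of $\zeta^{g(x_1)}$ differ by the factor $\zeta$. It follows that
\[\big|\E[\zeta^{g(x_1)-g(x_0)}\mid\mathcal G]\big|\leq q\,\Prob(\text{escape}\mid\mathcal G).\]
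If there is an escape, Lemma~\ref{lem:tree} gives a set $Y\in\mathcal Y_m(o)$ such that each block of $Y\setminus\{o\}$ is bad or fails.

For each layer $t$, choose $Y_t\in\mathcal Y_m(o)$ and $T_t\subset Y_t\setminus\{o\}$. Pick one site from each block of each $T_t$. A ball of radius $r$ in $\Z^d$ meets at most $(2r+1)^{i-1}$ layers. So by Lemma~\ref{lem:tree}(b), the chosen sites form a $K$-thin set with $K=K(i)$. By~\eqref{eq:badsites} and a union bound over the sites, all these blocks are bad in their layers with probability at most
\[\prod_t\big(d^{4D}e^{-cd^5}\big)^{|T_t|}\leq\prod_t\epsilon^{|T_t|}.\]
Only finitely many local events are involved, so we may use this bound after letting the ambient box grow to $\Z^d$. Sum over the choices of $Y_t$ and $T_t$ in~\eqref{eq:slice} to obtain
\[w(\gamma)\leq\Big(q\,e^{Cd2^m}(2\epsilon)^{2^m-1}\Big)^{n_1\cdots n_{i-1}}\leq\exp\big(-2^mn_1\cdots n_{i-1}\big)\]
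for large $d$. This implies (A).
\end{proof}

\section{The Perimeter Law}\label{sec:per}

\begin{Proposition}\label{prop:per}
Let $d\to\infty$ along a sequence, with admissible $\beta$. Suppose that there is an $m>0$ with $w(\gamma)\to m^{|\gamma|}$ for every pattern $\gamma$. Then for all large $d$ in the sequence,
\begin{equation}\tag{B}
\inf_\gamma\frac{\log w_{\beta'}(\gamma)}{\Per(\gamma)}>-\infty\quad\text{for every }\beta'>\beta,
\end{equation}
where the infimum is over hyperrectangular boundaries.
\end{Proposition}

Constants in this section may depend on $m$. Call the first $i+1$ coordinate directions the \emph{base}. Among the others, choose disjoint sets $I$ and $I'$, each of size $\lfloor d/3\rfloor$. Let $X=\Z^{i+1}\times[0,1]^{I'}$, regarded as a subcomplex of $\Z^d$.

\subsection{Detours}

Let $e$ be a cell of $X$ and let $j\in I$. The \emph{detour} $e^j$ is $e$ plus the boundary of the plaquette spanned by $e$ and direction $j$, with the sign chosen so that $e$ cancels. It has $2i-1$ cells, and $\partial e^j=\partial e$. Detours in different directions have disjoint supports.

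Say that $j$ and $j'$ are equivalent for $e$ if $e^j-e^{j'}\in\Null$. Let $\psi(e)=e^j$, where $j$ is the first element of a largest equivalence class, and extend $\psi$ linearly. Call a plaquette $\sigma$ of $X$ \emph{good} if $\psi(\partial\sigma)\in\Null$, and \emph{bad} otherwise.

We detect bad plaquettes with a polynomial in small Wilson loop variables. Let $\lambda=m^{2i-1}$ and set
\[S_e=\frac1{|I|}\sum_{j\in I}W_{e^j},\qquad\Pi_\sigma=\prod_{e\in\partial\sigma}S_e,\qquad O_\sigma=|\Pi_\sigma-\lambda^{2i}|^2+\sum_{e\in\partial\sigma}\big(|S_e|^2-\lambda^2\big)^2,\]
where the faces of $\sigma$ carry their induced orientations. Expanding $O_\sigma$ gives a constant plus a combination of Wilson loop variables of cycles, with total weight at most $C$. Let $O'_\sigma$ be the real part of what remains when we drop the terms in which a direction of $I$ is repeated. Then $|O_\sigma-O'_\sigma|\leq C/d$. Each remaining cycle is a pattern of dimension at most $5i$, made of at most $4i$ disjoint detours. If it has $n$ detours, its expectation tends to $\lambda^n$. Therefore
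\begin{equation}\label{eq:meanO}
\E O_\sigma\to0.
\end{equation}

\begin{Lemma}\label{lem:detect}
There is a $c_*>0$ such that $\E[O_\sigma\mid\Null]\geq c_*$ whenever $\sigma$ is bad.
\end{Lemma}

\begin{proof}
Suppose that $\E[O_\sigma\mid\Null]\leq\eta$, with $\eta$ small. For a face $e$, let $x_1\geq x_2\geq\cdots$ be the fractions of $I$ in its equivalence classes, and let $p=\sum_nx_n^2$. By~\eqref{eq:cond}, $\E[|S_e|^2\mid\Null]=p$. Similarly, $\E[|S_e|^4\mid\Null]$ is the fraction of quadruples with $e^{j_1}-e^{j_2}+e^{j_3}-e^{j_4}\in\Null$. This relation holds if $j_1\sim j_2$ and $j_3\sim j_4$, or if $j_1\sim j_4$ and $j_3\sim j_2$. So the fraction is at least $2p^2-\sum_nx_n^4$, and
\[\eta\geq(p-\lambda^2)^2+p^2-\sum_nx_n^4\geq(p-\lambda^2)^2+p(p-x_1^2).\]
Hence $p\geq\lambda^2/2$ and $x_2^2\leq p-x_1^2\leq C\eta$.

Next, $\E[\Pi_\sigma\mid\Null]$ is the fraction of tuples $(j_e)_{e\in\partial\sigma}$ with $\sum_ee^{j_e}\in\Null$. If all indices but one are fixed, the values of the last index that satisfy this relation lie in a single class. So the solutions in which some $j_e$ is outside the class of $\psi(e)$ make up a fraction at most $C\sqrt\eta$. If $\sigma$ is bad there are no other solutions, and then $\E[\Pi_\sigma\mid\Null]\leq C\sqrt\eta$. But $|\E[\Pi_\sigma\mid\Null]-\lambda^{2i}|\leq\sqrt\eta$. These bounds are incompatible for small $\eta$.
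\end{proof}

\subsection{A Random Embedding of the Base}

Proposition~\ref{prop:conc} controls averages of $O_\sigma$ over many translates. To use it, we push the base into $X$ at random, in the spirit of Gromov's random cones~\cite{Gro10}.

Let $k=4i(2i-1)+5$. For each vertex $x\in\Z^{i+1}$, choose a uniformly random list $L_x$ of $k$ distinct directions in $I'$. The lists are independent of each other and of $\Null$. For a face $\theta$ of the base, of any dimension, let $L_\theta$ be the union of the lists of its vertices, and define
\[B_\theta=\bigcup_{x\in\theta}\big\{v\in[0,1]^{I'}:v_j=1\text{ for }j\in L_x,\ \ v_j=0\text{ for }j\notin L_\theta\big\}.\]
Every cube in this union contains the indicator vector of $L_\theta$, so $B_\theta$ is contractible. Also, $B_{\theta'}\subset B_\theta$ when $\theta'\subset\theta$. By the acyclic carrier theorem, that is, by induction on dimension, there is a chain map $\Psi$ from the base to $X$ that sends vertices to vertices and has $\Psi(\theta)$ supported in $\theta\times B_\theta$. For the same reason, $\Psi$ is chain homotopic to the inclusion of the base by a homotopy carried by $\theta\times[0,1]^{L_\theta}$. Each of these carriers has at most $C$ faces.

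Call a base plaquette $\theta$ \emph{blocked} if $\theta\times B_\theta$ contains a bad plaquette.

\begin{Lemma}\label{lem:blocked}
There are numbers $\epsilon_d\to0$ such that any $n$ base plaquettes with pairwise disjoint vertex sets are all blocked with probability at most $\epsilon_d^n$.
\end{Lemma}

\begin{proof}
Let $\theta$ be a base plaquette whose least vertex is the origin. The lists at its vertices are disjoint with probability at least $1-C/d$. Let $F_\theta$ be the average over disjoint lists of $c_*^{-1}\sum_\sigma O'_\sigma$, where $\sigma$ ranges over the plaquettes of $\theta\times B_\theta$.

We check that $F_\theta$ is a smoothed observable of bounded complexity. For disjoint lists, the plaquettes $\sigma$ are indexed by a fixed finite set that records the positions in the lists. Each of them has $v_j=1$ for all $j\in L_x$, for some vertex $x$. If we fix the other lists, then $\sigma$ is the translate of a fixed plaquette by the indicator vector of $L_x$. The law of this vector has atoms at most $Cd^{-k}$, and the patterns in $O'_\sigma$ have at most $k-5$ cells, as required.

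Let $F$ be the sum of $F_\theta$ over the $i+1$ choices of $\theta$. Then $\E F\to0$ by~\eqref{eq:meanO}. By Lemma~\ref{lem:detect} and $O_\sigma\geq0$, a base plaquette with least vertex $y$ satisfies
\[\Prob(\theta\text{ is blocked}\mid\Null)\leq C/d+\E[F(y)\mid\Null].\]
Given $\Null$, these events are independent for plaquettes with disjoint vertex sets. Every finite subset of $\Z^{i+1}$ is $3^{i+1}$-thin. Sum over the set of least vertices $y$ at which $\E[F(y)\mid\Null]>\E F+1/d$, and apply Proposition~\ref{prop:conc}. This proves the lemma with $\epsilon_d=C/d+|\E F|+e^{-cd^3}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:per}}

\begin{proof}
By symmetry, assume that $\gamma=\partial r$ with $r=\prod_{j\leq i}[0,n_j]\times\{0\}\subset\Z^{i+1}$. Join two $(i+1)$-cubes of the base if they share a blocked plaquette. Any $n$ base plaquettes include at least $cn$ with disjoint vertex sets. So by Lemma~\ref{lem:blocked}, for large $d$, a self-avoiding path of $n$ steps starts at a given cube with probability at most $e^{-n}$.

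Call a cluster of cubes \emph{short} if it is finite and its projection along the last base direction lies in $r$. For each short cluster that crosses a blocked plaquette of $r$, take the chain formed by its cubes above $r$. Add the boundaries of these chains to $r$, with the sign that cancels their bottom faces. The result is a chain $\Sigma$ with $\partial\Sigma=\gamma$.

The two cubes on either side of a blocked plaquette lie in the same cluster. So the only blocked plaquettes in the support of $\Sigma$ are those $\theta\subset r$ whose cluster is not short. Such a cluster contains a path of at least $\dist(\theta,\gamma)$ steps from the cube above $\theta$. If $b$ is the number of blocked plaquettes in $\Sigma$, then
\[\E b\leq\sum_{\theta\subset r}e^{-\dist(\theta,\gamma)}\leq C\Per(\gamma).\]

Let $H$ be the least size of a set of plaquettes whose boundaries, together with $\Null$, generate a group containing $\gamma$. Write
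\[\gamma=(\gamma-\Psi\gamma)+(\Psi\gamma-\psi\Psi\gamma)+\psi(\partial\Psi\Sigma).\]
The first term bounds a chain with at most $C\Per(\gamma)$ plaquettes, by the chain homotopy. So does the second, since each $e-\psi(e)$ bounds a single plaquette. The third is a combination of the cycles $\psi(\partial\sigma)$, for $\sigma$ in the support of $\Psi\Sigma$. These lie in $\Null$ when $\sigma$ is good. At most $Cb$ of the $\sigma$ are bad, and each $\psi(\partial\sigma)$ bounds a chain with at most $2i+1$ plaquettes. Hence $\E H\leq C\Per(\gamma)$.

Let $\beta'>\beta$, and take $\varepsilon$ from Lemma~\ref{lem:sprinkle}. The event $V_\gamma$ occurs if the independent percolation contains a set of $H$ plaquettes as above. By Jensen's inequality,
\[w_{\beta'}(\gamma)=\mu^{\mathbf f}_{\beta'}(V_\gamma)\geq\E\,\varepsilon^H\geq\varepsilon^{C\Per(\gamma)}.\qedhere\]
\end{proof}

\section{Sharpness of the Phase Transition}\label{sec:proof}

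Every sequence of admissible pairs $(d,\beta)$ with $d\to\infty$ has a subsequence as in Proposition~\ref{prop:mf}. If the limit $\rho$ is uniform, then (A) eventually holds along it, by Proposition~\ref{prop:area}. Otherwise $\hat\rho(1)\neq0$, and (B) eventually holds by Proposition~\ref{prop:per}. Arguing by contradiction, we find a $d_0$ such that for all $d\geq d_0$:
\begin{itemize}
\item every admissible $\beta$ satisfies (A) or (B);
\item those with $J\leq3J_c/4$ satisfy (A), and those with $J\geq3J_c/2$ satisfy (B).
\end{itemize}
Note that (B) at $\beta$ rules out (A) at every larger inverse temperature.

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $d\geq d_0$, and let $\beta_c$ be the supremum of all $\beta$ at which (A) holds. Regular values are dense, so the value of $J$ at $\beta_c$ lies in $[3J_c/4,3J_c/2]$. By monotonicity and left-continuity, (A) holds for all $\beta\leq\beta_c$. Together with Lemma~\ref{lem:basic}, this proves (a), with $c_1(\beta)\geq1/(20d^4)$.

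If $\beta'>\beta_c$, choose an admissible $\beta\in(\beta_c,\beta')$. Since (A) fails at $\beta$, (B) holds there, which gives the lower bound in (b) at $\beta'$. The upper bound is in Lemma~\ref{lem:basic}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:first}]
For each $d$, choose admissible $\beta_-<\beta_c<\beta_+$ within $d^{-2}$ of $\beta_c$. We may also require that $w_{\beta_-}(\partial\sigma)$ is within $1/d$ of $w_{\beta_c}(\partial\sigma)$, and that $w_{\beta_+}(\partial\sigma)$ is within $1/d$ of $\lim_{\beta\downarrow\beta_c}w_\beta(\partial\sigma)$. Given any sequence of dimensions, pass to a subsequence along which Proposition~\ref{prop:mf} applies to both $\beta_-$ and $\beta_+$. The two limits $J_*$ are equal.

Property (B) fails at $\beta_-$, so the corresponding maximizer is uniform. Hence $J_*\leq J_c$ and $w_{\beta_-}(\partial\sigma)\to0$. Property (A) fails at $\beta_+$, so the corresponding maximizer $\rho$ is not uniform. Hence $J_*\geq J_c$ and $w_{\beta_+}(\partial\sigma)\to|\hat\rho(1)|^{2i}>0$. Since the original sequence was arbitrary, the three limit statements follow.

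At a regular $\beta$, the derivative of the pressure is a positive constant times $\sum_uw_\beta(u\partial\sigma)$. Each term is nondecreasing in $\beta$, and for large $d$ the term with $u=1$ jumps at $\beta_c$. So the pressure is not differentiable there. The bound on $c_1$ was obtained above.
\end{proof}

\end{document}
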